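\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,esint}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{MainCa}[Main]{Corollary}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Remark}[Th]{Remark}
\newtheorem*{Problem}{Problem}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\CN}{\operatorname{CN}}
\newcommand{\BN}{\operatorname{BN}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\lip}{\operatorname{lip}}

\title{Traces of Sobolev spaces to arbitrary subsets of metric measure spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\allowdisplaybreaks
\begin{abstract}
Let $p\in(1,\infty)$ and let $X$ be a complete metric space with a uniformly locally doubling measure and a weak local $(1,p)$-Poincar\'e inequality. We give an intrinsic description of the trace space of $W^1_p(X)$ to every closed set $S\subset X$ and construct a bounded linear extension operator. The constants do not depend on $S$. This removes the lower content regularity assumption from a theorem of Tyulenev and covers, in particular, all closed subsets of $\mathbb R^n$ for $1<p\le n$. We also describe the traces taken with respect to any measure that vanishes on sets of $p$-capacity zero.
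\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Restrictions of first-order Sobolev functions to a closed set $S$ are well understood when $S$ is large near each of its points and at every scale. Tyulenev \cite{T23} developed this theory in metric measure spaces, measuring size by a Hausdorff content. We show that the trace problems posed in his paper can be solved with no assumption on $S$.

Throughout, $p\in(1,\infty)$ and $X=(X,d,\mu)$ is \textit{$p$-admissible} in the sense of \cite{T23}. Thus $X$ is complete and separable, closed balls $B(x,r)$ have finite positive measure, and for every $R>0$ the following hold for all balls of radius at most $R$, with constants depending on $R$:
\begin{itemize}
\item[A)] the doubling inequality for $\mu$;
\item[B)] the weak $(1,p)$-Poincar\'e inequality.
\end{itemize}
A \textit{measure} is a Borel measure that is finite on bounded sets. We write $C_p$ for the Sobolev capacity, ``q.e.'' for ``outside a set of capacity zero'', and $\m\ll C_p$ if $\m$ vanishes on Borel sets of capacity zero.

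\medskip
\textbf{Statement of the problem.}
For $F\in W^1_p(X)$ put $\overline F(x):=\varlimsup_{r\to0}\fint_{B(x,r)}F\,d\mu$. The \textit{sharp trace space} $W^1_p(X)|_S$ consists of the restrictions $\overline F|_S$, identified when they agree q.e. If $\m\ll C_p$, the \textit{$\m$-trace space} $W^1_p(X)|^{\m}$ consists of the $\m$-equivalence classes of the functions $\overline F$. Both carry the quotient norm. The two problems of \cite{T23} are as follows.

\begin{Problem}
For the sharp trace space to a closed set, and for the $\m$-trace space:
\begin{itemize}
\item[\textbf{(Q1)}] decide which functions belong to the space;
\item[\textbf{(Q2)}] compute the norm intrinsically, up to constants;
\item[\textbf{(Q3)}] decide whether the trace operator has a bounded linear right inverse.
\end{itemize}
\end{Problem}

\textbf{Previously known results.}
\begin{itemize}
\item[\textbf{(R1)}] For $X=\mathbb R^n$ and $p>n$, Shvartsman treated all closed sets \cite{Sh09}, and also the sum of a homogeneous Sobolev space and $L_p(\m)$ \cite{Sh12}. Drake \cite{Dr} studied such sums for higher smoothness, again with $p>n$.
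\item[\textbf{(R2)}] Ahlfors--David regular subsets of metric spaces were studied in \cite{Sh07,SS}, and thick subsets of $\mathbb R^n$ in \cite{Ry,VT}. The closest result to ours is that of \cite{T23}. It answers (Q1)--(Q3) for closed sets that are lower content regular of some codimension $\theta<p$, and for special measures on them.
\item[\textbf{(R3)}] For compact $S\subset\mathbb R^n$ of positive $s$-dimensional content and $\max\{1,n-s\}<p\le n$, an almost sharp description is given in \cite{T25}. The extension operators there take values in $W^1_{p-\varepsilon}(\mathbb R^n)$.
\item[\textbf{(R4)}] The analogue of (Q3) for weighted trees was answered by Fefferman and Klartag \cite{FK} in the radially symmetric binary case, and for all finite trees in the recent preprint \cite{Tree}.
\end{itemize}
To our knowledge, the problem for general closed sets has remained open even in $\mathbb R^n$ for $1<p\le n$, apart from the Hilbert space answer to (Q3) when $p=2$.

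\medskip
\textbf{Statements of the main results.}
Fix $\epsilon\in(0,\epsilon_0]$, where $\epsilon_0=\epsilon_0(p,X)$ is given in \eqref{eps}. Put $r_k:=\epsilon^k$ and $B_k(x):=B(x,r_k)$. For a sequence of measures $\{\m_k\}_{k\ge0}$ and a ball $B$ let
\[
\tau_k(B):=\Bigl(\frac{r_k^p\,\m_k(B)}{\mu(B)}\Bigr)^{\frac1{p-1}},\qquad \tau_k(x):=\tau_k(B_k(x)).
\]
Given $A\ge1$, we call the sequence \textit{$A$-balanced} if, for all $k\ge0$,
\begin{itemize}
\item[\textbf{(M1)}] $\tau_k\le A$ on $X$;
\item[\textbf{(M2)}] $\m_{k+1}=v_k\m_k$, where $1+A^{-1}\tau_{k+1}\le v_k\le1+A\tau_k$ holds $\m_0$-a.e.
\end{itemize}
Then $\m_k=\omega_k\m_0$ with $1=\omega_0\le\omega_1\le\cdots$. We put $\omega_\infty:=\lim\omega_k$ and $\m_\infty:=\omega_\infty\m_0$; the value $\omega_\infty=\infty$ is allowed. Our version of Calder\'on's maximal function is
\[
f^\sharp(x):=\sup\ \frac{\tau_k(B)}{r_k}\,\inf_{c\in\mathbb R}\Bigl(\fint_B|f-c|^p\,d\m_k\Bigr)^{\frac1p},
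\]
where the supremum is over $k\ge0$ and balls $B=2B_k(z)$ with $d(x,z)<2r_k$. Averages over null sets are zero. The \textit{Calder\'on functional} of a Borel function $f$ is
\[
\CN(f):=\|f\|_{L_p(\m_0)}+\|f^\sharp\|_{L_p(X)}.
\]

The first result is the analytic core of the paper.

\begin{Main}\label{A}
Let $\{\m_k\}$ be $A$-balanced. Then $\m_0\ll C_p$, and for every Borel function $f$
\[
\CN(f)\approx\inf_{F\in W^1_p(X)}\Bigl(\|F\|_{W^1_p(X)}+\|f-\overline F\|_{L_p(\m_\infty)}\Bigr).
\]
There is a linear operator $\Ext$ on $\{f:\CN(f)<\infty\}$ such that $F=\Ext f$ attains the infimum up to a constant factor. All constants depend only on $p$, $X$, $\epsilon$ and $A$.
\end{Main}

A Besov-type functional equivalent to $\CN$ is given in \eqref{BN}. In the remaining statements, $A_0$ and all other constants depend only on $p$, $X$ and $\epsilon$. A function on $S$ is \textit{quasicontinuous} if its restriction to $S\setminus O$ is finite and continuous for open sets $O$ of arbitrarily small capacity.

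The second result answers (Q1)--(Q3) for the sharp trace.

\begin{Main}\label{B}
Every closed set $S\subset X$ carries an $A_0$-balanced sequence $\{\m_k\}$ with the following properties.
\begin{itemize}
\item[(1)] A Borel function $f:S\to\mathbb R$ belongs to $W^1_p(X)|_S$ if and only if it is quasicontinuous and $\CN(f)<\infty$. In this case $\|f\|_{W^1_p(X)|_S}\approx\CN(f)$.
\item[(2)] $\Ext:W^1_p(X)|_S\to W^1_p(X)$ is a bounded linear right inverse of the trace operator.
\item[(3)] $W^1_p(X)|^{\m_0}=\{f:\CN(f)<\infty\}$, and the natural map from $W^1_p(X)|_S$ onto this space is an isometric isomorphism.
\end{itemize}
\end{Main}

The measures are obtained from $\mu$ and $S$ by an explicit recursion and a weak limit (Lemma \ref{construction}). The third result answers (Q1)--(Q3) for every $\m$-trace.

\begin{Main}\label{C}
Let $\m\ll C_p$ be a measure.
\begin{itemize}
\item[(1)] There is an $A_0$-balanced sequence with $\m_\infty=\m$. Thus Theorem \ref{A} describes the sum $W^1_p(X)+L_p(\m)$.
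\item[(2)] Let $\CN_n$ be the functional of such a sequence for the measure $n\m$, $n\in\mathbb N$. Then $f\in W^1_p(X)|^{\m}$ if and only if $\sup_n\CN_n(f)<\infty$, and this supremum is equivalent to the trace norm. The $\m$-trace operator has a linear right inverse of norm at most $C$.
\end{itemize}
\end{Main}

\begin{MainCa}\label{Dcor}
For every set $S\subset X$, closed or not, the sharp trace operator has a linear right inverse of norm at most $C$.
\end{MainCa}

The restriction $p>1$ is necessary: for $p=1$ there is no bounded linear extension even from a hyperplane \cite{Pe}. For lower content regular sets, \cite{T23} works with $L_1$-oscillations and also gives a Brudnyi--Shvartsman functional; we do not reprove those refinements. Example 8.2 shows that the exponent $p$ in $f^\sharp$ cannot be lowered in Theorem \ref{A}.

\medskip
\textbf{The new ingredients.}
Two schemes come from \cite{T23}: the measures are built by reducing mass from fine scales to coarse ones, and the extension is the limit of successive corrections. We change both.
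\begin{itemize}
\item The numbers $\tau_k(x)$ have the form of the terms of a Wolff potential \cite{HW}. In \cite{T23} they are comparable to $1$ on $S$. Here they may be arbitrarily small, and they determine the growth of $\m_k$. This makes a one-dimensional Hardy inequality available at each point of $S$.
\item At each scale the approximation moves towards the local average of $f$ by a fraction proportional to $\tau_k$. This is related in spirit to the Markov kernels of \cite{FK}, but no result on trees is used.
\item A stopping time for $\tau_k/r_k$ allows us to add up the gradients of these partial corrections with no loss of integrability.
\end{itemize}

\textbf{Organization of the paper.}
Section 1 contains background. Sections 2 and 3 deal with balanced sequences and the stopping time. Section 4 constructs the extension operator, Section 5 compares the two functionals, and Section 6 proves the direct trace inequality. The main results are proved in Section 7, and Section 8 gives examples.

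\section{Preliminaries}

We write $W:=W^1_p(X)$, $|DF|$ for the minimal $p$-weak upper gradient, $\lip F$ for the pointwise Lipschitz constant, and $p':=p/(p-1)$. Positive constants $C,c$ depend only on $p$, $X$, $\epsilon$ and $A$.

\subsection{Sobolev calculus}
The following facts are standard. See \cite{BB,HKST}, and \cite{BB18} and the preliminary section of \cite{T23} for local assumptions.

\begin{Prop}\label{facts}
\begin{itemize}
\item[(1)] Closed balls are compact. The space $W$ is reflexive and separable, and compactly supported Lipschitz functions are dense in it. If $F$ is locally Lipschitz and $F,\lip F\in L_p(X)$, then $F\in W$ and $|DF|\le\lip F$.
\item[(2)] (Keith--Zhong) There are $q\in[1,p)$ and $\lambda\ge1$ such that, for $F\in W$ and all balls $B$ of radius $r\le4$,
\[
\fint_B|F-F_B|\,d\mu\le Cr\Bigl(\fint_{\lambda B}|DF|^q\,d\mu\Bigr)^{\frac1q},\qquad F_B:=\fint_BF\,d\mu.
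\]
The operator $Mg(x):=\sup_{r\le10\lambda}(\fint_{B(x,r)}|g|^q\,d\mu)^{1/q}$ is bounded on $L_p(X)$.
\item[(3)] For $F\in W$, the function $\overline F$ is quasicontinuous and has Lebesgue points q.e. If $F_n\to F$ in $W$, then $\overline{F_n}\to\overline F$ q.e.\ along a subsequence.
\item[(4)] $C_p$ is countably subadditive, $C_p(E)=\inf\{C_p(O):O\supset E\text{ open}\}$, and
$C_p(E)\approx\inf\{\|V\|_W^p:\overline V=1\text{ q.e.\ on }E\}$.
\end{itemize}
\end{Prop}

\begin{Remark}\label{weak}
A bounded sequence in $W$ that converges in $L_p(X)$ converges weakly in $W$. Each of the conditions ``$\overline F=f$ q.e.\ on $H$'', ``$\overline F\ge\frac12$ q.e.\ on $H$'' and ``$\|f-\overline F\|_{L_p(\m)}\le\eta$'', where $\m\ll C_p$, defines a convex subset of $W$. It is closed by (3) and Fatou's lemma, and hence weakly closed.
\end{Remark}

\subsection{Dyadic cubes}
Choose $L\ge1$ with $\mu(B(x,5r))\le L\mu(B(x,r/12))$ for all $x\in X$, $r\le1$, and put
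\begin{equation}\label{eps}
\epsilon_0:=\min\{1/20,\ 2^{-p},\ 1/(8L^2)\}.
\end{equation}
By \cite[Theorem 2.1]{KRS}, applied to the metric $4d$, there are partitions $\D_k$, $k\ge0$, of $X$ into Borel sets (\textit{cubes}) such that $\D_{k+1}$ refines $\D_k$ and each $Q\in\D_k$ has a point $z_Q$ with
\[
B(z_Q,r_k/12)\subset Q\subset B(z_Q,r_k/3).
\]
A cube is always considered together with its generation $k(Q)$, and an inclusion $Q\subset R$ of cubes means also that $k(Q)\ge k(R)$. Let $Q_k(x)$ be the cube of $\D_k$ that contains $x$. For $Q\in\D_k$ put
\[
B_Q:=B(z_Q,2r_k),\qquad Q^+:=B(z_Q,r_k/2).
\]
Then $\mu(B_Q)\le L\mu(Q)$, and each point lies in at most $L$ of the balls $B_Q$, $Q\in\D_k$. Normalizing the functions $(1/2-d(\cdot,z_Q)/r_k)_+$, we obtain a partition of unity $\{\varphi_Q\}_{Q\in\D_k}$ by $C/r_k$-Lipschitz functions with $\operatorname{supp}\varphi_Q\subset Q^+$.

\section{Balanced sequences of measures}

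\subsection{Elementary properties}
Let $\{\m_k\}$ be $A$-balanced. We put
\[
t_Q:=\tau_{k(Q)}(B_Q),\qquad T_k:=\sum_{0\le i\le k}\tau_i,\qquad T_{-1}:=0,\qquad \tau_k:\equiv1\ \text{ for }k<0.
\]
Since $1\le v_k\le1+A^2$ and $\mu$ is doubling,
\begin{equation}\label{nested}
\tau_k(B')+\tau_{k+1}(B')\le C\tau_k(B)\quad\text{for balls $B'\subset B$ with radii in }[r_{k+1},2r_k].
\end{equation}
In particular,
\begin{align}
\tau_k(y)&\le Ct_Q&&\text{if }Q\in\D_k,\ d(y,z_Q)\le r_k;\label{c1}\\
\tau_k(2B_k(z))&\le C\tau_{k-1}(y)&&\text{if }y\in2B_k(z);\label{c2}\\
t_Q&\le Ct_R&&\text{if }Q\in\D_{k+1},\ R\in\D_k,\ d(z_Q,z_R)\le r_k.\label{c3}
\end{align}
For $k=0$, inequality \eqref{c2} follows from (M1) by covering $2B_0(z)$ with unit balls. We also have $t_Q\le C$, and $\tau_k\le C\tau_{k-1}$ for all $k\in\mathbb Z$.

\subsection{Construction}
Let $\psi(t):=\min\{1,(2-t)_+\}$. For a measure $\nu$ define
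\[
\Theta_k[\nu](x):=\Bigl(r_k^p\,\frac{\int\psi(d(x,y)/r_k)\,d\nu(y)}{\int\psi(d(x,y)/r_k)\,d\mu(y)}\Bigr)^{\frac1{p-1}},\qquad
\mathcal R_k\nu:=(1+\Theta_k[\nu])^{1-p}\,\nu.
\]
We consider the backward recursion
\begin{equation}\label{rec}
\m_{k-1}=\mathcal R_k\m_k.
\end{equation}
Weak convergence of measures is tested against $C_c(X)$.

\begin{Lm}\label{construction}
There is $A_0=A_0(p,X,\epsilon)$ such that the following hold.
\begin{itemize}
\item[(1)] A sequence satisfying \eqref{rec} for all $k\ge1$ is $A_0$-balanced.
\item[(2)] Let $U$ be a union of cubes of $\D_n$. Put $\m_k:=r_k^{-p}\mu\lfloor_U$ for $k\ge n$, and define $\m_{n-1},\dots,\m_0$ by \eqref{rec}. This sequence is $A_0$-balanced.
\item[(3)] Suppose that, for each $n$, the measures $\m^n_0,\dots,\m^n_n$ satisfy \eqref{rec}. Then, along a subsequence of $n$, we have $\m^n_k\rightharpoonup\m_k$ for every $k$, and $\{\m_k\}$ satisfies \eqref{rec} for all $k\ge1$.
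\end{itemize}
\end{Lm}

\begin{proof}
On $B(x,r_k/2)$ we have $\Theta_k[\nu]^{p-1}\ge r_k^p\nu(B(x,r_k/2))/\mu(B(x,3r_k))$. Hence
\begin{equation}\label{mass}
(\mathcal R_k\nu)(B(x,r_k/2))\le r_k^{-p}\mu(B(x,3r_k))
\end{equation}
for every $\nu$, and a covering argument gives $\Theta_{k-1}[\mathcal R_k\nu]\le C$. Therefore, in both (1) and (2), $\tau_k\le C\Theta_k[\m_k]\le C$ for all $k$. This is (M1).

If \eqref{rec} holds for an index $k$, then $v_{k-1}=(1+\Theta_k[\m_k])^{p-1}\le C$, so $v_{k-1}-1\approx\Theta_k[\m_k]$. Also $\Theta_k[\m_k]\le C\tau_{k-1}$, because $2r_k\le r_{k-1}$ and $\m_k\le C\m_{k-1}$. This gives (M2) for $v_{k-1}$. In (2), for $k\ge n$ and $y\in U$ we have $Q_k(y)\subset U\cap B_k(y)$. Thus $\tau_k(y)\approx1$ and $v_k=\epsilon^{-p}$, and (M2) holds again.

In (3), a diagonal subsequence converges by \eqref{mass}. The functions $\Theta_k[\m_k^n]$ are continuous and converge locally uniformly to $\Theta_k[\m_k]$. So \eqref{rec} passes to the limit.
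\end{proof}

\section{Thin cubes}

\textit{In Sections 3--6 an $A$-balanced sequence $\{\m_k\}$ is fixed.}

By \eqref{c1} and (M2), we can choose $\delta>0$ so small that
\begin{equation}\label{delta}
v_k\le2\quad\m_0\text{-a.e.\ on }B_k(z_Q)\quad\text{whenever }Q\in\D_k\text{ and }t_Q<\delta.
\end{equation}
A cube $Q$ is \textit{thin} if $t_Q<\delta$, and \textit{thick} otherwise.

We assign a thin cube $\pi(Q)\supset Q$ to each thin cube $Q$, by induction on the generation. Suppose that $Q$ has a thin parent $\widehat Q$, and that $t_Q\le\epsilon^{k(Q)-k(P)}t_P$ for $P=\pi(\widehat Q)$. Then put $\pi(Q):=P$. In all other cases put $\pi(Q):=Q$. Let $\mathcal F$ be the range of $\pi$, and let $m(Q):=k(Q)-k(\pi(Q))$. If $\pi(Q)=P$, then every cube $R$ with $Q\subset R\subset P$ is thin and has $\pi(R)=P$.

\begin{Lm}\label{stop}
\begin{itemize}
\item[(1)] If $Q\in\D_k$ is thin and $P=\pi(Q)$, then $t_Q\le\epsilon^{m(Q)}t_P$, $B_k(z_Q)\subset B_P$, and $\m_{k+1}\le2^{m(Q)+1}\m_{k(P)}$ on $B_k(z_Q)$.
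\item[(2)] There are disjoint Borel sets $E_P\subset P$, $P\in\mathcal F$, with $\mu(E_P)\ge\frac12\mu(P)$.
\item[(3)] For all numbers $a_Q\ge0$,
\[
\Bigl\|\sum_{Q\text{ thin}}a_Q\chi_Q\Bigr\|^p_{L_p(X)}\le C\sum_{Q\text{ thin}}2^{(p-1)m(Q)}a_Q^p\,\mu(Q).
\]
\end{itemize}
\end{Lm}

\begin{proof}
(1) The first inequality holds by construction. If $Q\subset R\subset P$, then $B_k(z_Q)\subset B_{k(R)}(z_R)$. Apply \eqref{delta} to each such $R$.

(2) Let $P\in\mathcal F\cap\D_i$. Let $E_P$ consist of the $x\in P$ for which $Q_k(x)$ is thin and $\pi(Q_k(x))=P$ for all $k\ge i$. These sets are disjoint. The set $P\setminus E_P$ is a union of cubes $Q\in\D_{i+m}$, $m\ge1$, with $\pi(\widehat Q)=P$ and $t_Q>\epsilon^mt_P$. For such a cube, $B_Q\subset B_{i+m-1}(z_{\widehat Q})$. By (1), $\m_{i+m}(B_Q)\le2^m\m_i(B_Q)$ and $B_Q\subset B_P$; in particular $t_P>0$. Therefore
\[
\mu(Q)\le\mu(B_Q)=r_{i+m}^p\,\m_{i+m}(B_Q)\,t_Q^{1-p}\le(2\epsilon)^m\mu(B_P)\frac{\m_i(B_Q)}{\m_i(B_P)}.
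\]
Summing over $Q$ and using \eqref{eps}, we get $\mu(P\setminus E_P)\le L^2\mu(P)\sum_{m\ge1}(2\epsilon)^m\le\frac12\mu(P)$.

(3) We claim that, for every cube $R$,
\[
\sum_{Q\subset R,\ Q\text{ thin}}2^{-m(Q)}\mu(Q)\le6\mu(R).
\]
The cubes with $\pi(Q)\subset R$ contribute at most $2\sum_{P\in\mathcal F,\,P\subset R}\mu(P)\le4\mu(R)$, by (2). The others have $m(Q)\ge k(Q)-k(R)$ and contribute at most $2\mu(R)$. The dyadic Carleson embedding theorem now gives
\[
\sum_{Q\text{ thin}}2^{-m(Q)}\mu(Q)\Bigl(\fint_Q|h|\,d\mu\Bigr)^{p'}\le C\|h\|^{p'}_{L_{p'}(X)}.
\]
Apply H\"older's inequality to $\sum_Qa_Q\int_Q|h|\,d\mu$ and take the supremum over $\|h\|_{L_{p'}(X)}\le1$.
\end{proof}

\section{Extension operator}

For $f\in L_p(\m_0)$ and $Q\in\D_k$ put
\[
f_Q:=\fint_{B_Q}f\,d\m_k,\qquad e_Q:=t_Q\int_{B_Q}|f-f_Q|^p\,d\m_k.
\]
A cube $R\in\D_j$ is \textit{active} if $R^+$ meets a thin cube of $\D_{j+2}$. Let $\mathcal A$ be the family of active cubes. The \textit{Besov functional} is defined by
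\begin{equation}\label{BN}
\BN(f)^p:=\|f\|^p_{L_p(\m_0)}+\sum_{R\in\mathcal A}e_R+\sup_{k\ge0}\sum_{R\in\D_k}e_R.
\end{equation}

Let $s_Q:=\min\{1,Kt_Q\}$ and $\sigma_k:=\sum_{Q\in\D_k}s_Q\varphi_Q$. By \eqref{c1} and \eqref{c3}, we can fix $K=K(p,X,\epsilon,A)$ so large that
\begin{itemize}
\item[\textbf{(E1)}] $\sigma_k(x)\ge\min\{1,(A+1)\tau_k(y)\}$ whenever $d(x,y)\le r_k/2$;
\item[\textbf{(E2)}] if $Q_{k+1}(x)$ is thick, then $s_R=1$ for all $R\in\D_k$ with $x\in R^+$.
\end{itemize}
We define locally Lipschitz functions, depending linearly on $f$, by
\begin{equation}\label{Fk}
F_{-1}:=0,\qquad F_k:=F_{k-1}+\sum_{Q\in\D_k}s_Q\varphi_Q\,(f_Q-F_{k-1}).
\end{equation}

\begin{Th}\label{ext}
If $\BN(f)<\infty$, then for all $k\ge0$
\begin{equation}\label{extest}
\|F_k\|_W+r_k^{-1}\|F_k-F_{k-1}\|_{L_p(X)}+\|f-F_{k-1}\|_{L_p(\m_k)}\le C\,\BN(f).
\end{equation}
Consequently, $\Ext f:=\lim F_k$ exists in $L_p(X)$ and weakly in $W$. Moreover,
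\begin{equation}\label{tail}
\|\Ext f-F_k\|_{L_p(X)}\le Cr_k\BN(f),\qquad\|F_k\|_{L_p(X)}\le C(k)\|f\|_{L_p(\m_0)}.
\end{equation}
\end{Th}

\begin{proof}
\textit{Step 1.} Put $b_{-1}:=\widetilde b_{-1}:=|f|^p$. For $j\ge0$ let
\[
\widetilde b_j:=\omega_j\sum_{R\in\D_j}t_R\,\chi_{B_R}|f-f_R|^p,
\]
and let $b_j$ be the same expression with the sum restricted to active cubes. Put
\[
U_k:=\sum_{j=-1}^{k-1}e^{-(T_{k-1}-T_j)}\,b_j.
\]
By \eqref{BN}, both $\sum_j\int b_j\,d\m_0$ and each $\int\widetilde b_j\,d\m_0$ are at most $\BN(f)^p$. We claim that, for $y$ outside a fixed $\m_0$-null set and all $x\in B(y,3r_k)$,
\begin{equation}\label{key}
\omega_k(y)|f(y)-F_{k-1}(x)|^p\le CU_k(y)+C\widetilde b_{k-1}(y),
\end{equation}
and that the last term can be omitted if $Q_{k+1}(x)$ is thin.

Let $\Pi_j:=\prod_{j<i<k}(1-\sigma_i(x))$. By \eqref{Fk}, $F_{k-1}(x)$ is a convex combination of $0$, with weight $\Pi_{-1}$, and of the numbers $f_R$, $R\in\D_j$, $0\le j<k$, with weights $\Pi_js_R\varphi_R(x)$. Hence
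\[
|f(y)-F_{k-1}(x)|^p\le\Pi_{-1}|f(y)|^p+\sum_{j=0}^{k-1}\Pi_j\sum_{R\in\D_j}s_R\varphi_R(x)|f(y)-f_R|^p.
\]
For $i<k$ we have $d(x,y)\le r_i/2$. So (E1) and (M2) give $v_i(y)(1-\sigma_i(x))\le e^{-\tau_i(y)}$, and therefore
\[
\omega_k(y)\,\Pi_j\le\omega_{j+1}(y)\,e^{-(T_{k-1}(y)-T_j(y))}.
\]
Here $\omega_{j+1}\le C\omega_j$ for $j\ge0$, and $\omega_0=1$. Next, if $R\in\D_j$, $j<k$ and $\varphi_R(x)\ne0$, then $y\in B_R$. If in addition $j\le k-2$ and $\Pi_j\ne0$, then $\sigma_{j+1}(x)<1$. By (E2) the cube $Q_{j+2}(x)$ is then thin, so $R$ is active. For $j=k-1$, the cube $R$ is active provided that $Q_{k+1}(x)$ is thin. Since $s_R\le Kt_R$, the claim follows.

Taking $x=y$ in \eqref{key} and integrating against $\m_0$, we obtain the bound for the third term in \eqref{extest}.

\textit{Step 2.} Put
\[
g_k(x):=r_k^{-1}\sum_{Q\in\D_k:\,x\in Q^+}s_Q|f_Q-F_{k-1}(x)|.
\]
Then $|F_k-F_{k-1}|\le r_kg_k$. The identity
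\[
F_k(x')-F_k(x)=(1-\sigma_k(x'))\bigl(F_{k-1}(x')-F_{k-1}(x)\bigr)+\sum_{Q\in\D_k}\bigl(\varphi_Q(x')-\varphi_Q(x)\bigr)s_Q\bigl(f_Q-F_{k-1}(x)\bigr)
\]
shows that
\begin{equation}\label{liprec}
\lip F_k\le\lip F_{k-1}+Cg_k.
\end{equation}
By Jensen's inequality and the definition of $t_Q$, for every $a\in\mathbb R$,
\begin{equation}\label{jensen}
r_k^{-p}s_Q^p|f_Q-a|^p\le\frac{K^pt_Q}{\mu(B_Q)}\int_{B_Q}|f-a|^p\,d\m_k.
\end{equation}
With $a=0$, this and $|F_k|\le\sum_{j\le k}\sum_{Q\in\D_j}s_Q\varphi_Q|f_Q|$ give the second inequality in \eqref{tail}. With $a=F_{k-1}(x)$, it follows from \eqref{key} that
\begin{equation}\label{gk}
g_k(x)^p\le C\sum_{Q\in\D_k:\,x\in Q^+}\frac{t_Q}{\mu(B_Q)}\int_{B_Q}(U_k+\widetilde b_{k-1})\,d\m_0,
\end{equation}
where $\widetilde b_{k-1}$ can be omitted if $Q_{k+1}(x)$ is thin. Integration gives $\|g_k\|_{L_p(X)}\le C\BN(f)$. This bounds the second term in \eqref{extest}. It also gives $\|F_k\|_{L_p(X)}\le C\BN(f)$ and the first inequality in \eqref{tail}.

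\textit{Step 3.} For a thin cube $Q'\in\D_{k+1}$, $k\ge0$, put $a_{Q'}:=\sup_{Q'}g_k$. For thin cubes of $\D_0$ put $a_{Q'}:=0$. We prove that
\begin{equation}\label{thinsum}
\Bigl\|\sum_{Q'\text{ thin}}a_{Q'}\chi_{Q'}\Bigr\|_{L_p(X)}\le C\BN(f).
\end{equation}
By \eqref{gk},
\[
a_{Q'}^p\,\mu(Q')\le C\sum_{Q\in\D_k:\,Q^+\cap Q'\ne\emptyset}t_Q\int_{B_Q}U_k\,d\m_0.
\]
Let $m=m(Q')$ and $P=\pi(Q')$. Every $Q$ in this sum satisfies
\begin{equation}\label{decay}
t_Q\le C\epsilon^m\tau_{k-m-1}(y)\qquad\text{for all }y\in B_Q.
\end{equation}
For $m\le1$ this follows from \eqref{c2}. For $m\ge2$, let $Q''\in\D_{k-1}$ contain $Q'$. Then $\pi(Q'')=P$ and $B_Q\subset B_{k-1}(z_{Q''})\subset B_P$. Since $k(P)=k+1-m$, inequality \eqref{c3}, Lemma \ref{stop}(1) and \eqref{c2} give
\[
t_Q\le Ct_{Q''}\le C\epsilon^mt_P\le C\epsilon^m\tau_{k-m}(y)\le C\epsilon^m\tau_{k-m-1}(y).
\]

For fixed $k$ and $y$, the number of pairs $(Q,Q')$ as above with $y\in B_Q$ is bounded. As $2^{p-1}\epsilon\le\frac12$, we obtain
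\[
\sum_{Q'\text{ thin}}2^{(p-1)m(Q')}a_{Q'}^p\mu(Q')\le C\sum_{m\ge0}2^{-m}\int\sum_{j\ge-1}b_j\sum_{k>j}\tau_{k-m-1}\,e^{-(T_{k-1}-T_j)}\,d\m_0.
\]
In the innermost sum, each of the first $m+1$ terms is at most $A$. The remaining terms add up to at most
\[
\sum_{l>j}\tau_l\,e^{-(T_l-T_j)}\le\int_0^\infty e^{-t}\,dt=1.
\]
So the right-hand side is at most $C\sum_j\int b_j\,d\m_0\le C\BN(f)^p$. Lemma \ref{stop}(3) now gives \eqref{thinsum}.

\textit{Step 4.} Fix $N\ge0$ and $x\in X$. Let $k$ be the largest number in $\{0,\dots,N\}$ for which $Q_{k+1}(x)$ is thick, and let $k=-1$ if there is none. By \eqref{liprec},
\[
\lip F_N(x)\le\lip F_k(x)+C\sum_{Q'\text{ thin}}a_{Q'}\chi_{Q'}(x).
\]
The first term is zero if $k=-1$. Let $k\ge0$ and $Q:=Q_{k+1}(x)$. By (E2), near $x$ we have
\[
F_k=f_Q+\sum_{R\in\D_k:\,x\in R^+}\varphi_R\,(f_R-f_Q).
\]
For these cubes $R$ we have $B_Q\subset B_R$, and $t_R\ge c$ by \eqref{c3}. Also $\m_{k+1}(B_Q)\ge cr_k^{-p}\mu(B_R)$, because $Q$ is thick. Hence
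\[
|f_R-f_Q|^p\le\fint_{B_Q}|f-f_R|^p\,d\m_{k+1}\le Cr_k^p\,\frac{e_R}{\mu(B_R)}.
\]
If $k<N$, then $Q_{k+2}(x)$ is thin, so these cubes $R$ are active. In every case, therefore,
\[
(\lip F_k(x))^p\le C\sum_{R\in\mathcal A\cup\D_N}\frac{e_R}{\mu(B_R)}\,\chi_{R^+}(x).
\]
The integral of the right-hand side is at most $C\BN(f)^p$. Together with \eqref{thinsum}, this gives $\|\lip F_N\|_{L_p(X)}\le C\BN(f)$. So \eqref{extest} holds, and the weak convergence follows from Remark \ref{weak}.
\end{proof}

\section{Comparison of the trace functionals}

From the definitions, for $B=2B_k(z)$,
\begin{equation}\label{form}
\frac{\tau_k(B)^p}{r_k^p}\inf_c\fint_B|f-c|^p\,d\m_k=\frac{\tau_k(B)}{\mu(B)}\inf_c\int_B|f-c|^p\,d\m_k.
\end{equation}

\begin{Th}\label{compare}
$\BN(f)\le C\,\CN(f)$ for all $f\in L_p(\m_0)$.
\end{Th}

\begin{proof}
For $R\in\D_j$ we have $e_R\le2^pt_R\inf_c\int_{B_R}|f-c|^p\,d\m_j$. By \eqref{form},
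\begin{equation}\label{eR}
e_R\le2^p\mu(B_R)f^\sharp(x)^p\qquad\text{if }d(x,z_R)<2r_j.
\end{equation}
Averaging over $x\in R$ gives $\sum_{R\in\D_j}e_R\le C\|f^\sharp\|^p_{L_p(X)}$ for every $j$.

For each active $R\in\D_j$ choose a thin cube $Q'\in\D_{j+2}$ that meets $R^+$, and assign $R$ to $\pi(Q')$. Fix $P\in\mathcal F\cap\D_i$. We show that the cubes assigned to $P$ satisfy
\begin{equation}\label{assigned}
\sum_Re_R\le C\int_{E_P}(f^\sharp)^p\,d\mu.
\end{equation}
Since the sets $E_P$ are disjoint, this will prove the theorem.

If $j\ge i$, then $i\le j\le i+2$ or $j\le i+2$ is not forced, so we separate the cases by the sign of $j-i$ as follows.

\textit{Case $j\le i$.} Since $Q'\subset P$, we have $j\le i\le j+2$. There are boundedly many such $R$. For each of them, $P\subset B(z_R,7r_j/6)$ and $\mu(B_R)\le C\mu(E_P)$. Their contribution is bounded by averaging \eqref{eR} over $E_P$.

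\textit{Case $j>i$.} Let $Q''\in\D_{j-1}$ contain $Q'$. Then $\pi(Q'')=P$ and $B_R\subset B_{j-1}(z_{Q''})\subset B_P$. By \eqref{c3} and Lemma \ref{stop}(1), $t_R\le C\epsilon^{j-i}t_P$ and $\m_j\le2^{j-i}\m_i$ on $B_R$. Hence
\[
e_R\le C(2\epsilon)^{j-i}\,t_P\int_{B_R}|f-f_P|^p\,d\m_i.
\]
The sum over $R\in\D_j$ and $j>i$ is at most $Ce_P$. Averaging \eqref{eR} for the cube $P$ over $E_P$, we obtain \eqref{assigned}.
\end{proof}

\section{Trace inequalities}

\begin{Th}\label{direct}
We have $\m_0\ll C_p$. For all $F\in W$ and all Borel functions $u$,
\[
\CN(\overline F)\le C\|F\|_W,\qquad\CN(u)\le C\|u\|_{L_p(\m_\infty)}.
\]
\end{Th}

\begin{proof}
\textit{Step 1.} Put $\Delta_0:=1$, $\Delta_k:=\omega_k-\omega_{k-1}$ for $k\ge1$, and $k^-:=\max\{k-1,0\}$. By (M1) and the lower bound in (M2),
\begin{equation}\label{Delta}
\tau_k\omega_k\le C\Delta_k\qquad\m_0\text{-a.e.}
\end{equation}
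Let $B=2B_k(z)$ and $x\in B$. By \eqref{c2} and \eqref{Delta}, $\tau_k(B)\omega_k\le C\Delta_{k^-}$ a.e.\ on $B$. So, for $w\ge0$,
\begin{equation}\label{Phi}
\frac{\tau_k(B)}{\mu(B)}\int_Bw\,d\m_k\le C\Phi_k[w](x),\qquad
\Phi_k[w](x):=\int_{4B_k(x)}\frac{\Delta_{k^-}(y)\,w(y)}{\mu(B_k(y))}\,d\m_0(y).
\end{equation}
By Fubini's theorem, $\int\Phi_k[w]\,d\mu\le C\int\Delta_{k^-}w\,d\m_0$. Take $w=|u|^p$, use \eqref{form}, and note that $\sum_k\Delta_{k^-}\le2\omega_\infty$. This proves the inequality for $u$.

\textit{Step 2.} Let $F\in W$ and $g:=|DF|$. Define
\[
h_k(y):=\max_{0\le i\le k}\Bigl(\fint_{5\lambda B_i(z_{Q_i(y)})}g^q\,d\mu\Bigr)^{\frac1q},\qquad\gamma_k:=h_k-h_{k-1},\qquad\Gamma_k:=\sum_{j\ge k}r_j\gamma_j,
\]
with $h_{-1}:=0$. The function $\gamma_k\ge0$ is constant on each cube of $\D_k$. By doubling, $h_k(y)\le CMg(x)$ if $d(x,y)\le4r_k$. In particular,
\begin{equation}\label{gamma}
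\sum_j\int\gamma_j^p\,d\mu\le\int\Bigl(\sum_j\gamma_j\Bigr)^pd\mu\le C\|g\|^p_{L_p(X)}.
\end{equation}
Let $y\in B=2B_k(z)$ be a Lebesgue point of $\overline F$. Telescoping over the balls $4B_j(y)$, $j\ge k$, and using Proposition \ref{facts}(2), we get
\begin{equation}\label{tele}
|\overline F(y)-F_B|\le C\sum_{j\ge k}r_jh_j(y)\le Cr_kh_k(y)+C\Gamma_k(y).
\end{equation}

\textit{Step 3.} We claim that
\begin{equation}\label{hardy}
\int\sum_k\Delta_k\Gamma_k^p\,d\m_0\le C\|g\|^p_{L_p(X)}.
\end{equation}
We use the Hardy--Copson inequality, recalling its proof. By \eqref{Delta}, $\Delta_k>0$ holds $\m_0$-a.e. If only finitely many $\gamma_j$ are nonzero, summation by parts and H\"older's inequality give
\begin{align*}
\sum_k\Delta_k\Gamma_k^p&=\sum_k\omega_k(\Gamma_k^p-\Gamma_{k+1}^p)\le p\sum_k\omega_kr_k\gamma_k\Gamma_k^{p-1}\\
&\le p\Bigl(\sum_k\Delta_k^{1-p}\omega_k^pr_k^p\gamma_k^p\Bigr)^{\frac1p}\Bigl(\sum_k\Delta_k\Gamma_k^p\Bigr)^{\frac1{p'}}.
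\end{align*}
By truncation and \eqref{Delta}, it follows in general that
\[
\sum_k\Delta_k\Gamma_k^p\le C\sum_k\tau_k^{1-p}\omega_kr_k^p\gamma_k^p.
\]
If $y\in Q\in\D_k$, then $Q\subset B_k(y)$, so $\tau_k(y)^{p-1}\ge cr_k^p\m_k(Q)/\mu(Q)$. Thus $\int_Qr_k^p\tau_k^{1-p}\,d\m_k\le C\mu(Q)$. Since $\gamma_k$ is constant on $Q$, \eqref{hardy} follows from \eqref{gamma}.

\textit{Step 4.} As $h_0=\gamma_0$, inequality \eqref{tele} with $k=0$ gives $|\overline F(y)|\le\fint_{2B_0(y)}|F|\,d\mu+C\Gamma_0(y)$ on the set $\Lambda_F$ of Lebesgue points. By (M1), Fubini's theorem and \eqref{hardy},
\[
\int_{\Lambda_F}|\overline F|^p\,d\m_0\le C\|F\|^p_W.
\]
If $F=1$ a.e.\ on an open set $O$, then $O\subset\Lambda_F$. Hence $\m_0(O)\le C\,C_p(O)$, and $\m_0\ll C_p$ by Proposition \ref{facts}(4). It follows that $\m_0(X\setminus\Lambda_F)=0$ for every $F\in W$, and that $\|\overline F\|_{L_p(\m_0)}\le C\|F\|_W$.

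Finally, take $c=F_B$ in \eqref{form} and apply \eqref{tele} and \eqref{Phi}. Since $\tau_k(B)\le C$,
\[
(\overline F)^\sharp(x)^p\le CMg(x)^p+C\sum_k\Phi_k[\Gamma_k^p](x).
\]
Because $\Gamma_k\le\Gamma_{k^-}$, inequality \eqref{hardy} shows that the integral of the right-hand side is at most $C\|g\|^p_{L_p(X)}$.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{A}]
The functional $\CN$ is subadditive. So Theorem \ref{direct} gives
\[
\CN(f)\le C\|F\|_W+C\|f-\overline F\|_{L_p(\m_\infty)}\qquad\text{for every }F\in W.
\]
Conversely, let $\BN(f)<\infty$ and $F=\Ext f$. By Theorem \ref{ext}, $\|F\|_W\le C\BN(f)$, and $\|f-F_k\|_{L_p(\m_j)}\le C\BN(f)$ for $k\ge j$. By Remark \ref{weak}, $\|f-\overline F\|_{L_p(\m_j)}\le C\BN(f)$. Let $j\to\infty$ and apply Theorem \ref{compare}. The same chain of inequalities shows that $\BN\approx\CN$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
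\textit{Step 1.} Let $S_n$ be the union of the cubes of $\D_n$ that meet $\{x:\operatorname{dist}(x,S)<r_n\}$. Let $\{\m_k^n\}_k$ be the sequence of Lemma \ref{construction}(2) for $U=S_n$; a superscript $n$ marks the objects built from it. Along a subsequence, $\m^n_k\rightharpoonup\m_k$ for all $k$. The limit is $A_0$-balanced by Lemma \ref{construction}, and it is carried by $S$.

The measure $\m_0^n$ has the same null sets as $\mu\lfloor_{S_n}$, and $\omega^n_\infty=\infty$. By Theorem \ref{A}, for every $G\in W$ the function $F^n:=\Ext^n\overline G$ equals $G$ a.e.\ on $S_n$. As $S$ lies in the interior of $S_n$,
\begin{equation}\label{approx}
\overline{F^n}=\overline G\ \text{ on }S,\qquad\|F^n\|_W\le C\|G\|_W.
\end{equation}

\textit{Step 2. If $G\in W$ and $\overline G=0$ $\m_0$-a.e., then $\overline G=0$ q.e.\ on $S$.}

We have $\|\overline G\|_{L_p(\m^n_0)}\to\|\overline G\|_{L_p(\m_0)}$ for every $G\in W$. For compactly supported Lipschitz functions this is weak convergence of the measures. The general case follows by density, since Theorem \ref{direct} is uniform in $n$. For our $G$ the limit is zero. By \eqref{tail},
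\[
\|F^n\|_{L_p(X)}\le C(k)\|\overline G\|_{L_p(\m_0^n)}+Cr_k\|G\|_W.
\]
Letting $n\to\infty$ and then $k\to\infty$, we see that $F^n\to0$ in $L_p(X)$. The claim follows from \eqref{approx} and Remark \ref{weak}.

\textit{Step 3. We have $\omega_\infty=\infty$ $\m_0$-a.e.}

Suppose not. By (M2), $\sum_i\tau_i<\infty$ on a set of positive $\m_0$-measure. By \eqref{c2}, there are a compact set $H\subset S$ with $\m_0(H)>0$ and an integer $j\ge1$ such that
\begin{equation}\label{small}
K\sum_{i\ge j}\ \max_{Q\in\D_i:\,y\in Q^+}t_Q<\frac14\qquad\text{for all }y\in H.
\end{equation}
The recursion \eqref{Fk} may be started at generation $j$, with $F_{j-1}:=0$. Indeed, $\{r_j^p\m^n_{j+k}\}_k$ is $A_0$-balanced on the $p$-admissible space $(X,r_j^{-1}d,\mu)$. The cubes $\D_{j+k}$, the numbers $t^n_Q$ and the choices of $L$, $\delta$, $K$ remain valid there. So Theorem \ref{ext} and \eqref{approx} hold for the restarted recursion, with constants that may depend on $j$ but not on $n$.

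Apply it to a compactly supported Lipschitz function $G$ with $0\le G\le1$ and $G=1$ on $H$. We obtain functions $F^n_k$ with limit $F^n$, where $\overline{F^n}=1$ on $H$. By \eqref{Fk},
\[
0\le F_k^n\le\sum_{i=j}^k\sigma_i^n.
\]
The balls $B_Q$ are compact, so $\varlimsup_nt^n_Q\le t_Q$. By \eqref{small}, for each $k\ge j$ we can choose $n(k)$ such that $F_k^{n(k)}\le\frac12$ on $H$.

The functions $V_k:=F^{n(k)}-F_k^{n(k)}$ are bounded in $W$, tend to zero in $L_p(X)$ by \eqref{tail}, and satisfy $\overline{V_k}\ge\frac12$ on $H$. Remark \ref{weak} forces $C_p(H)=0$. This contradicts $\m_0\ll C_p$.

\textit{Step 4.} By Step 3, $\|u\|_{L_p(\m_\infty)}$ is finite only if $u=0$ $\m_0$-a.e. So Theorem \ref{A} says that $\CN$ is equivalent to the $\m_0$-trace norm, and that $\Ext$ is a right inverse of the $\m_0$-trace operator. By Step 2 and $\m_0\ll C_p$, the two trace operators have the same kernel. This proves (2), (3) and the norm equivalence in (1). The conditions in (1) are necessary by Proposition \ref{facts}(3).

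Conversely, let $f$ be quasicontinuous with $\CN(f)<\infty$. Then $u:=f-\overline{\Ext f}$ is quasicontinuous on $S$ and vanishes $\m_0$-a.e. Given $\eta>0$, choose an open set $O$ with $C_p(O)<\eta$ such that $u$ is continuous on $S\setminus O$. Choose $V\in W$ with $\overline V=1$ on $O$ and $\|V\|_W^p\le C\eta$. The set $H:=\{x\in S\setminus O:u(x)=0\}$ is closed, and $\m_0$ is carried by $H\cup O$.

Let $\zeta$ be a compactly supported Lipschitz function vanishing on $H$. Then $\zeta(1-\overline V)=0$ $\m_0$-a.e., and hence q.e.\ on $S$ by Step 2. Using countably many such $\zeta$, we get $\overline V=1$ q.e.\ on $S\setminus H$. Therefore
\[
C_p(\{x\in S:u(x)\ne0\})\le C_p(S\setminus H)\le C\eta.
\]
As $\eta$ is arbitrary, $f=\overline{\Ext f}$ q.e.\ on $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
\textit{Step 1. We have $\sum_k\Theta_k[\m]<\infty$ $\m$-a.e.}

We adapt the usual proof of the weak type estimate for Wolff potentials (cf.\ \cite[Chapter 6]{AH}). Suppose that the series diverges on a compact set $H$ with $\m(H)>0$. Then $C_p(H)>0$. Let $\{\nu_k\}$ be the sequence given by Theorem \ref{B} for $H$, and let $\tau_k$, $T_k$, $\omega_k$ refer to it. By Theorem \ref{B}(3), $\nu_0\ne0$.

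If $z\in B_k(y)$ and $i<k$, then $\tau_{i+1}(y)\le C\tau_i(z)$ by \eqref{nested}. So (M1) and (M2) give $\omega_k(z)\ge ce^{cT_k(y)}$ for $\nu_0$-a.e.\ $z\in B_k(y)$. Consequently,
\[
\theta_k(y):=\Bigl(\frac{r_k^p\,\nu_0(B_k(y))}{\mu(B_k(y))}\Bigr)^{\frac1{p-1}}\le C\tau_k(y)e^{-cT_k(y)},\qquad\sum_k\theta_k(y)\le C.
\]
By the $5r$-covering lemma, $J(y):=\sup_{r\le1}\m(B(y,r))/\nu_0(B(y,5r))$ is finite for $\nu_0$-a.e.\ $y$. Since $10r_k\le r_{k-1}$,
\[
\Theta_k[\m](y)\le CJ(y)^{\frac1{p-1}}\theta_{k-1}(y),\qquad k\ge1.
\]
So the series converges at some point of $H$, a contradiction.

\textit{Step 2.} Put $\m^n_n:=\m$, define $\m^n_k$ for $k<n$ by \eqref{rec}, and pass to a limit $\{\m_k\}$ as in Lemma \ref{construction}(3). Since $\Theta_i[\nu]$ is monotone in $\nu$,
\[
\rho_k\m\le\m_k^n\le\m,\qquad\rho_k:=\prod_{i>k}(1+\Theta_i[\m])^{1-p}.
\]
The same bounds hold for $\m_k$. By Step 1, $\rho_k\uparrow1$ $\m$-a.e. Hence $\m_\infty=\m$, which proves (1).

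\textit{Step 3.} If $f=\overline G$ $\m$-a.e., then $\sup_n\CN_n(f)\le C\|G\|_W$ by Theorem \ref{A}. Conversely, suppose that this supremum is finite. Theorem \ref{A} gives functions $F^n$, depending linearly on $f$, with
\[
\|F^n\|_W+n^{1/p}\|f-\overline{F^n}\|_{L_p(\m)}\le C\sup_l\CN_l(f).
\]
Let $F$ be their weak limit along a fixed free ultrafilter on $\mathbb N$. It depends linearly on $f$ and satisfies $\|F\|_W\le C\sup_l\CN_l(f)$. By Remark \ref{weak}, $\overline F=f$ $\m$-a.e. This proves (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{Dcor}]
Let $\{G_i\}$ be dense in $I:=\{G\in W:\overline G=0\text{ q.e.\ on }S\}$. Choose open sets $O_l$ with $C_p(O_l)<1/l$ such that all $\overline{G_i}$ are continuous on $X\setminus O_l$. The sets
\[
H_l:=\{x\notin O_l:\overline{G_i}(x)=0\text{ for all }i\}
\]
are closed and cover $S$ up to a set of capacity zero. By Proposition \ref{facts}(3), $G\in I$ if and only if $\overline G=0$ q.e.\ on every $H_l$.

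Let $\m$ be a finite measure whose null sets are the common null sets of the measures $\m_0$ given by Theorem \ref{B} for the sets $H_l$. Then $\m\ll C_p$, and $I$ is the kernel of the $\m$-trace operator by Theorem \ref{B}(3). Both trace spaces are thus isometric to $W/I$, and Theorem \ref{C}(2) applies.
\end{proof}

\section{Examples}

\textit{Example 8.1.} Let $\theta<p$ and let $\{\mathfrak n_k\}$ be a $\theta$-regular sequence of measures on $S$ in the sense of \cite{T23}, with parameter $\epsilon_*$. Put $\epsilon:=\epsilon_*^l$ and $\m_k:=\epsilon^{k(\theta-p)}\mathfrak n_{kl}$. The conditions of \cite{T23} say that $\tau_k$ is uniformly bounded on $X$ and bounded away from zero on $S$, and that
\[
C_3^{-1}\epsilon^{\theta-p}\le v_k\le C_3\epsilon^{-p}
\]
with $C_3$ independent of $k$ and $l$. For large $l$ the sequence is balanced and $\omega_\infty=\infty$. So Theorem \ref{A} describes the $\mathfrak n_0$-trace space. The additional strong regularity condition imposed in \cite{T23} is not needed for this description.

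\medskip
\textit{Example 8.2.} Theorem \ref{A} becomes false if the $L_p$-oscillation in $f^\sharp$ is replaced by an $L_s$-oscillation with $1\le s<p$.

Let $X=\mathbb R^n$, $1<p<n$ and $1\le l<N$. Let $H$ be the unit ball, and let $H'$ be a ball of radius $r_N$ at distance $2r_l$ from $H$. Put
\[
\m_k:=r_k^{-p}\mathcal L^n\lfloor_H+c_k\mathcal L^n\lfloor_{H'}.
\]
Here $c_k:=r_k^{-p}$ for $k\ge N$, and $c_k:=c_{k+1}/(1+u_k)$ for $k<N$, where
\[
u_k:=(r_N/r_k)^{\frac{n-p}{p-1}}\ \text{ for }l\le k<N,\qquad u_k:=1\ \text{ for }k<l.
\]
Then $c_k\approx r_N^{-p}$ for $l\le k\le N$. On $H'$ we have $\tau_k\approx u_k$ for $k<N$ and $\tau_k\approx1$ for $k\ge N$. On $H$ we have $\tau_k\approx1$. So the sequence is $A$-balanced with $A$ independent of $l$ and $N$, and $\omega_\infty=\infty$.

Let $f=\chi_{H'}$ and $\kappa:=r_N^{n-p}$. By Sobolev's inequality, the $p$th power of the trace norm of $f$ is at least $c\kappa$. On the other hand, $\|f\|^p_{L_p(\m_0)}\le C2^{-l}\kappa$. A ball $B=2B_k(z)$ contributes to the modified maximal function only if it meets both $H$ and $H'$, which forces $k\le l$. The $p$th power of its contribution is at most
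\[
C(l)\,\m_k(B)^{p'}\min\{1,\kappa/\m_k(B)\}^{p/s}\le C(l)\kappa^\beta,\qquad\beta:=\min\{p',p/s\}>1.
\]
All these balls lie in a fixed bounded set. So the $p$th power of the modified functional is at most $C2^{-l}\kappa+C(l)\kappa^\beta$. Letting $N\to\infty$ and then $l\to\infty$, we see that it does not control the trace norm.

\end{document}
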